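\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bs}{\backslash}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\begin{document}

\title{Unipotent flows on hyperbolic manifolds of infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the invariant sets, for Haar measure, of a unipotent flow on an arbitrary complete hyperbolic manifold. Away from the frames whose horodisc is properly immersed, they come from the action of the fundamental group on the sphere at infinity. It follows that Moore's ergodicity theorem holds on a manifold exactly when its geodesic flow is ergodic. The main step is a Mautner phenomenon for all nonsingular actions of simple Lie groups.
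\end{abstract}
\subjclass{37A17, 37A40, 22E40, 30F40}
\keywords{Unipotent flow, ergodicity, infinite volume, critical ray, Dirichlet polyhedron}
\maketitle

\section{Introduction}

A unipotent flow on a hyperbolic manifold $S$ slides each orthonormal frame along a horocycle. In algebraic terms $S=\Gamma\bs X$, the frames are the points of $\Gamma\bs G$, where $G$ is the identity component of the isometry group of $X$, and the flow is right multiplication by a one-parameter unipotent subgroup $U=\{u_s\}$. We allow $X$ to be any real, complex, quaternionic or octonionic hyperbolic space, and we use Haar measure on $\Gamma\bs G$. When $S$ has finite volume, all these flows are ergodic by Moore's theorem \cite{moore}. The proof treats an invariant set as a vector in a unitary representation, so it says nothing about invariant sets of infinite measure. Our problem is to find the invariant sets when no assumption is made on $\Gamma$.

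Our approach has a parallel in the work of Haas and Susskind \cite{HS} on flute surfaces. They single out the rays that leave a surface with a bounded waste of length, and relate them to the boundary of a Dirichlet polygon. They control these rays by showing that each excursion of a given size from a fixed geodesic scaffolding has a definite cost, so that only finitely many excursions can occur. Here the ray is replaced by a horodisc and the scaffolding by an invariant function. If the function does not come from the sphere at infinity, then each return of a horocycle costs a definite amount of oscillation. A measurable function can pay this only finitely often, and the whole horodisc is forced to leave the manifold.

To state the result, let $\{a_t\}$ be a one-parameter group of translations along a geodesic which normalizes and contracts $U$. The base points of the frames $xu_sa_t$, with $s\in\RR$ and $t\geq0$, sweep out a horodisc in $S$. In constant curvature it lies in the plane tangent to the first two vectors of $x$. Call $x$ \emph{escaping} if this map from $\RR\times[0,\infty)$ to $S$ is proper. The $U$-orbit of an escaping frame is a closed line. We prove

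\begin{thm}\label{main}
Let $S=\Gamma\bs X$ be any complete hyperbolic manifold and let $U$ be any one-parameter unipotent subgroup of $G$. On the set of frames that are not escaping, every bounded measurable $U$-invariant function agrees almost everywhere with a $\Gamma$-invariant function of the endpoint of the ray $\{xa_t\}$. The flow is ergodic if and only if $S$ has no nonconstant bounded harmonic function and the frames that are not escaping form a set of positive measure.
\end{thm}

The last condition can be dropped for regular covers of closed manifolds and for manifolds of small volume growth (Theorem \ref{covers}). We also find the exact range of Moore's theorem in rank one: all non-elliptic elements of $G$ act ergodically on $\Gamma\bs G$ if and only if the geodesic flow of $S$ is ergodic (Theorem \ref{moorethm}). This applies, for instance, to every finitely generated torsion-free Kleinian group whose limit set is the whole sphere. Theorem \ref{main} itself is a case of a result about all nonsingular actions of simple Lie groups of any rank (Theorem \ref{mautner}).

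Earlier work in infinite volume has mostly dealt with the full horospherical group. Sullivan \cite{sul81,sul82} found the conservative part of the action of a M\"obius group on the sphere, and proved that it carries no invariant line field. Our use of density points is modelled on that proof. Kaimanovich \cite{kai00a,kai00b} related the ergodicity of the horocycle flow of a surface to that of the boundary action. We regard the case of surfaces, and that of the full horospherical group in constant curvature, as belonging to these authors, and claim no novelty for them. Other horospherically invariant measures are studied, under geometric hypotheses, in \cite{BL,sarig,OP,LL}. The change of variables in Lemma \ref{cost} is of the kind used by Ratner \cite{ratner} and in \cite{LL}.

For smaller unipotent groups the closest results are those of Mohammadi and Oh \cite{MO} and of Maucourant and Schapira \cite{MS}, on the ergodicity of the Burger--Roblin measure. They require a finite Bowen--Margulis--Sullivan measure, and so cover Haar measure only when the volume is finite. We know of no earlier ergodicity criterion for Haar measure in infinite volume when $U$ is not horospherical.

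Section \ref{basic} fixes notation and recalls some standard facts. In Section \ref{escape} we show that escaping is the only obstruction to recurrence. Section \ref{lemmas} contains the lemmas on the cost of a return. They are used in Section \ref{invariant} to identify the invariant functions, to prove Theorem \ref{main}, and to compare escaping frames with critical rays. Section \ref{none} exhibits manifolds on which almost no frame escapes, and the last section treats Moore's theorem.

\section{Basic properties of unipotent flows}\label{basic}

We follow \cite{knapp} for Lie groups and \cite{zimmer} for measurable actions.

\subsection{The groups}
Let $G$ be a connected noncompact simple Lie group with finite center. Fix a connected simple subgroup $G_1$ of real rank one, possibly $G$ itself, and a maximal split subgroup $A=\{a_t=\exp tH\}$ of $G_1$. The operator $\ad H$ is diagonalizable over $\RR$ on the Lie algebra of $G$. Its positive and negative eigenspaces define unipotent subgroups $N$ and $N^-$. Let $L$ be the centralizer of $A$ in $G$. Then $Q=LN$ is a parabolic subgroup in which $N$ is normal. Multiplication is a diffeomorphism from $N^-\times L\times N$ onto an open subset $\Omega$ of $G$ with null complement.

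Let $V\subset N$ and $V^-\subset N^-$ be the unipotent subgroups of $G_1$ defined in the same way. We study the action of $V$. The following groups all arise in this manner:
\begin{itemize}
\item every one-parameter unipotent subgroup of $G$, with $G_1$ given by the Jacobson--Morozov theorem;
\item the group $N$, when $G=G_1$ has rank one;
\item every connected unipotent subgroup of $SO(n,1)$ of dimension $k\geq1$, with $G_1$ a copy of $SO^\circ(k+1,1)$.
\end{itemize}

Write $\delta_t(g)=a_tga_{-t}$. For $t>0$ this automorphism expands $N$, contracts $N^-$ and fixes $L$ pointwise. It multiplies Haar measure on $V$ by $e^{\kappa t}$, where $\kappa>0$ is the trace of $\ad H$ on the Lie algebra of $V$. Choose a compact set $\Sigma\subset V\setminus\{1\}$ with
$$V\setminus\{1\}=\bigcup_{k\in\ZZ}\delta_k(\Sigma).$$
For every $k_0$, the union of the sets $\delta_k(\Sigma)$ with $k\leq k_0$ is bounded.

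\subsection{The actions}
A \emph{nonsingular $G$-space} is a standard Borel space $Y$ with a Borel right action of $G$ and a $\sigma$-finite measure whose null sets are preserved by $G$. Convergence in measure refers to an equivalent probability measure. A function $f\in L^\infty(Y)$ is \emph{invariant} under a subgroup if, for each $g$ in the subgroup, $f(xg)=f(x)$ almost everywhere. We use two standard facts. The map $g\mapsto f(\,\cdot\,g)$ is continuous for convergence in measure. A function invariant under a closed subgroup has a bounded Borel representative which is invariant at every point.

We say that $V$ is \emph{recurrent} on a $V$-invariant Borel set $C$ if, for each Borel set $B\subset C$ and almost every $x\in B$, the set $\{v\in V: xv\in B\}$ is unbounded.

The principal example is $Y=\Gamma\bs G$, with $\Gamma$ discrete and with Haar measure $\mu$. The $Q$-invariant functions on $\Gamma\bs G$ are the same as the $\Gamma$-invariant functions on $G/Q$.

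\subsection{The manifolds}\label{manifolds}
Whenever we speak of a hyperbolic manifold $S=\Gamma\bs X$, the group $\Gamma$ is torsion-free and $G$ is the identity component of the isometry group of $X$. We scale the metric so that the largest sectional curvature is $-1$. Choose a point $o$ on the axis of $A$, and parametrize $A$ so that $a_to$ has unit speed. The eigenvalues of $\ad H$ on the Lie algebra of $N$ then lie in $\{1,2\}$. Thus $\kappa\geq\dim V$, with equality in real hyperbolic space.

Let $K$ be the stabilizer of $o$ and put $M=K\cap L$, so that $L=MA$. The quotient $\Gamma\bs G/M$ is the unit tangent bundle of $S$, and $A$ acts on it as the geodesic flow. Let $\pi:X\to S$ be the projection and put $p=\pi(o)$. The \emph{base point} of the frame $\Gamma g$ is $\pi(go)$, and we normalize $\mu$ so that it projects to the volume of $S$.

For $g\in G$ let $g^+\in\partial X$ be the endpoint of the ray $ga_to$, $t\geq0$. This identifies $G/Q$ with $\partial X$. The Poisson integral is an equivariant bijection from $L^\infty(\partial X)$ onto the bounded harmonic functions on $X$ \cite{furstenberg}. Hence $\Gamma$ is ergodic on $\partial X$ if and only if all bounded harmonic functions on $S$ are constant. In that case $S$ is called \emph{Liouville}.

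\section{Escaping frames}\label{escape}

In this section $G$ has any rank and $Y=\Gamma\bs G$. A point $x\in Y$ is \emph{escaping} if the map
$$V\times[0,\infty)\to Y,\qquad (v,t)\mapsto xva_t$$
is proper. For hyperbolic manifolds and $V=U$ this agrees with the definition in the introduction, since the base point map is proper. Let $D$ be the set of escaping points. It is a $V$-invariant Borel set, and the $V$-orbit of each of its points is closed.

\begin{prop}\label{recurrent}
The group $V$ is recurrent on $Y\setminus D$.
\end{prop}

The proof uses the time that an orbit spends in a Borel set $B$, namely
$$T_B(x)=\int_V\one_B(xv)\,dv .$$
This function is constant on $V$-orbits.

\begin{lemma}\label{wander}
Suppose that $T_B$ is finite on a subset of $B$ of positive measure. Then there are a Borel set $W\subset B$ of positive measure and a constant $c$ with $T_W\leq c$ everywhere. We may take $W$ to be the injective image of a bounded subset of $G$.
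\end{lemma}

\begin{proof}
Choose $c$ so that $\{x\in B:T_B(x)\leq c\}$ has positive measure. Let $W$ be a part of this set, of positive measure, lying in a small chart. If $xV$ misses $W$, then $T_W(x)=0$. If $xV$ meets $W$ at $x'$, then $T_W(x)=T_W(x')\leq T_B(x')\leq c$.
\end{proof}

\noindent\emph{Proof of Proposition \ref{recurrent}.}
For a compact set $E\subset Y$ put
$$I_E(x)=\int_0^\infty\!\!\int_V\one_E(xva_t)\,e^{-\kappa t}\,dv\,dt .$$
The measure $e^{-\kappa t}dv\,dt$ is left Haar measure on the group $VA$.

We first note that if $x\notin D$, then $I_E(x)=\infty$ for some $E$. Indeed, let $VA^+$ be the semigroup of elements $va_t$ with $t\geq0$. There is a divergent sequence $b_i\in VA^+$ for which the points $xb_i$ lie in a compact set $E_0$. Let $J\subset VA^+$ be compact and of positive measure. After passing to a subsequence, the sets $b_iJ\subset VA^+$ are disjoint. They all have the same measure, and $xb_iJ\subset E_0J$. So $E=E_0J$ will do.

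Now let $B\subset Y\setminus D$ be a Borel set. It suffices to show that $T_B=\infty$ almost everywhere on $B$. If this fails, take $W$ and $c$ from Lemma \ref{wander}. Substituting $y=xv$, we find for every compact $E$ that
$$\int_WI_E\,d\mu=\int_0^\infty e^{-\kappa t}\int_Y\one_E(ya_t)\,T_W(y)\,d\mu(y)\,dt\leq\frac{c\,\mu(E)}{\kappa}.$$
Let $E$ run through a compact exhaustion of $Y$. We conclude that almost every point of $W$ lies in $D$, a contradiction.
\hfill$\Box$

\section{Lemmas on the cost of a return}\label{lemmas}

We need three lemmas. The first is algebraic. The second says that the oscillation of a measurable function dies out at small scales. The third gives a lower bound for the oscillation caused by a return, and plays the part of the excursion estimate in \cite[Section 7]{HS}.

\begin{lemma}\label{generate}
If $w\in V$ and $w\neq1$, then $w$ and $N^-$ generate $G$.
\end{lemma}

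\begin{proof}
The Lie algebras of $N$ and $N^-$ generate a subalgebra normalized by $L$, and hence a nonzero ideal. So $N$ and $N^-$ generate $G$. In the same way $V$ and $V^-$ generate $G_1$.

Let $R$ be the group generated by $w$ and $N^-$. On the boundary of the symmetric space of $G_1$, the groups $V$ and $V^-$ fix distinct points $\xi^+$ and $\xi^-$. Each acts simply transitively on the complement of its fixed point. Therefore $w\xi^-\neq\xi^-$, and there is an $h\in V^-$ with $hw\xi^-=\xi^+$. Conjugation by $hw$ carries $V^-$ to $V$, so $R$ contains $G_1$. Now $G_1$ contains an element sending $H$ to $-H$, and this element conjugates $N^-$ to $N$. Hence $R=G$.
\end{proof}

Let $Z$ be a simply connected nilpotent Lie group. By \emph{dilations} of $Z$ we mean automorphisms $\lambda_\epsilon$, $\epsilon>0$, which act on the Lie algebra by $\epsilon^{P}$, where $P$ is diagonalizable with positive eigenvalues. Lebesgue's differentiation theorem holds in this setting \cite[Chapter 2]{FS}: if $F$ is bounded and measurable on $Z$, then for almost every $z_0$ and every compact $J\subset Z$,
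$$\lim_{\epsilon\to0}\int_J|F(z_0\lambda_\epsilon(z))-F(z_0)|\,dz=0 .$$

\begin{lemma}\label{density}
Let $Y$ be a nonsingular $Z$-space, and let $x\mapsto\varphi_x$ be a Borel map from $Y$ to a separable metric space with metric $\rho\leq1$. Let $\theta$ be a probability measure on $Z$ equivalent to Haar measure, let $\epsilon_k\to0$, and put
$$\omega_k(x)=\int_Z\rho\big(\varphi_{x\lambda_{\epsilon_k}(z)},\varphi_x\big)\,d\theta(z).$$
Then $\omega_k\to0$ almost everywhere. Consequently, every Borel set of positive measure contains a Borel set of positive measure on which $\omega_k\to0$ uniformly.
\end{lemma}

\begin{proof}
Fix $x$, and apply the differentiation theorem to the functions $F_j(z)=\rho(\varphi_{xz},\psi_j)$, where $\{\psi_j\}$ is a countable dense set. By the triangle inequality, $\omega_k(xz_0)\to0$ for almost every $z_0$. By Fubini's theorem there is a single $z_0$ for which this holds for almost every $x$. The action of $z_0$ preserves null sets, so $\omega_k\to0$ almost everywhere. The last statement is Egorov's theorem.
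\end{proof}

Now let $Y$ be a nonsingular $G$-space. Call a bounded Borel function $f$ on $Y$ \emph{regular} if it is $N$-invariant at every point and, for every $x$, the function
$$\varphi_x(l)=f(xl),\qquad l\in L,$$
is continuous. Give $C(L)$ a metric $\rho\leq1$ that induces uniform convergence on compact sets. Then $C(L)$ is separable and $x\mapsto\varphi_x$ is Borel. Since $L$ normalizes $N$, we have $\varphi_{xn}=\varphi_x$ for all $n\in N$. Fix a probability measure $\theta$ on $N^-$ equivalent to Haar measure. The \emph{oscillation} of $f$ at $x$, at scale $k$, is
\begin{equation}\label{osc}
\omega_k(x)=\int_{N^-}\rho\big(\varphi_{x\delta_k(h)},\varphi_x\big)\,d\theta(h).
\end{equation}
Lemma \ref{density} applies to it, with $Z=N^-$ and $\lambda_{e^{-t}}=\delta_t$.

\begin{lemma}\label{cost}
Let $f$ be regular and suppose that $\varphi_x$ is not constant. Then there is an $\eta>0$ such that
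$$\omega_k(x)+\omega_k(xv)\geq\eta\qquad\text{for all }k\in\ZZ\text{ and all }v\in\delta_k(\Sigma).$$
\end{lemma}

\begin{proof}
Write $\varphi=\varphi_x$. If the lemma fails, there are integers $k_i$ and points $w_i\in\Sigma$ such that, with $v_i=\delta_{k_i}(w_i)$, both $\omega_{k_i}(x)$ and $\omega_{k_i}(xv_i)$ tend to $0$. We may assume that $w_i\to w\in\Sigma$. Define maps from $N^-$ to $C(L)$ by
$$\Psi_i(h)=\varphi_{x\delta_{k_i}(h)},\qquad\Psi_i'(h)=\varphi_{xv_i\delta_{k_i}(h)} .$$
Since $\varphi_{xv_i}=\varphi$, both sequences converge to the constant map $\varphi$, in Haar measure on compact sets.

Let $O$ be the open set of $h\in N^-$ with $wh\in\Omega$. For $h\in O$ write
$$wh=\alpha(h)\,\beta(h)\,n(h)\in N^-LN .$$
The map $\alpha$ is the action of $w$ on $G/Q$, read in the chart $N^-$. It is therefore a diffeomorphism of $O$ onto its image. Let $O'$ be an open set with compact closure in $O$. For large $i$ there is a corresponding decomposition $w_ih=\alpha_i(h)\beta_i(h)n_i(h)$ on $O'$, and $\alpha_i\to\alpha$ and $\beta_i\to\beta$ in the $C^1$ topology there. The maps $\alpha_i$ are injective, their Jacobians are bounded below, and they send $O'$ into a fixed compact set. It follows that $\Psi_i\circ\alpha_i\to\varphi$ in measure on $O'$.

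Apply $\delta_{k_i}$ to the decomposition of $w_ih$. This gives
$$v_i\,\delta_{k_i}(h)=\delta_{k_i}(\alpha_i(h))\,\beta_i(h)\,\delta_{k_i}(n_i(h)).$$
The last factor lies in $N$, so it does not affect the functions $\varphi_y$. Hence
$$\Psi_i'(h)(l)=\Psi_i(\alpha_i(h))\big(\beta_i(h)\,l\big)\qquad(h\in O',\ l\in L).$$
Pass to a subsequence along which $\Psi_i'$ and $\Psi_i\circ\alpha_i$ converge almost everywhere on $O'$. In the limit we obtain
\begin{equation}\label{period}
\varphi(l)=\varphi(\beta(h)\,l)\qquad\text{for all }l\in L
\end{equation}
and almost every $h\in O'$. As $O'$ is arbitrary and both sides are continuous, \eqref{period} holds for all $h\in O$.

Define $\Phi$ on $\Omega$ by $\Phi(hln)=\varphi(l)$, and regard it as an element of $L^\infty(G)$. It is invariant under left translation by $N^-$. If $g=hln$ and $wg$ both lie in $\Omega$, then $h\in O$ and $wg\in\alpha(h)\beta(h)\,l\,N$. So $\Phi(wg)=\Phi(g)$ by \eqref{period}. Lemma \ref{generate} now shows that $\Phi$ is invariant under left translation by all of $G$, and is therefore constant almost everywhere. Being continuous on $\Omega$, it is constant there. Thus $\varphi$ is constant, contrary to hypothesis.
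\end{proof}

\section{Identifying the invariant functions}\label{invariant}

\subsection{A theorem on nonsingular actions}
For an action preserving a finite measure, the Mautner phenomenon \cite{mautner,moore} says that a $V$-invariant function is $G$-invariant. In general $G$ must be replaced by $Q$, as bounded harmonic functions show. With this change, recurrence can take the place of the finite invariant measure.

\begin{thm}\label{mautner}
Let $Y$ be a nonsingular $G$-space, and let $C\subset Y$ be a $V$-invariant Borel set on which $V$ is recurrent. Then every $V$-invariant function in $L^\infty(Y)$ that vanishes outside $C$ is $Q$-invariant. In particular, $C$ is $Q$-invariant up to a null set.
\end{thm}

We begin with functions that are already invariant under $N$.

\begin{prop}\label{levi}
Let $Y$ and $C$ be as in Theorem \ref{mautner}, and let $f\in L^\infty(Y)$ be $N$-invariant. Then for each $l\in L$ we have $f(xl)=f(x)$ for almost every $x\in C$.
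\end{prop}

\begin{proof}
Take a representative of $f$ that is $N$-invariant at every point. For $\psi\in C_c(L)$ the function $x\mapsto\int_Lf(xl)\psi(l)\,dl$ is regular. As $\psi$ runs through an approximate identity, these functions converge to $f$ in measure. So we may assume that $f$ is regular.

Suppose that $\varphi_x$ is nonconstant on a subset of $C$ of positive measure. By Lemma \ref{density}, this subset contains a Borel set $B$ of positive measure on which the oscillations \eqref{osc} tend to $0$ uniformly. Fix $x\in B$ and let $\eta$ be given by Lemma \ref{cost}. Choose $k_0$ so that $\omega_k<\eta/2$ on $B$ for all $k>k_0$. Then $xv\notin B$ whenever $v\in\delta_k(\Sigma)$ with $k>k_0$. So every point of $B$ has a bounded set of returns to $B$, which contradicts recurrence.
\end{proof}

\noindent\emph{Proof of Theorem \ref{mautner}.}
Let $\mathcal A$ be the set of $V$-invariant functions in $L^\infty(Y)$ that vanish outside $C$. We shall use the following remark three times. Let $R$ be a subgroup of $G$, and suppose that $f(xg)=f(x)$ almost everywhere on $C$, for all $f\in\mathcal A$ and $g\in R$. Then every $f\in\mathcal A$ is $R$-invariant. Indeed, the case $f=\one_C$ gives $Cg\subset C$ and $Cg^{-1}\subset C$ up to null sets, so both $f(xg)$ and $f(x)$ vanish almost everywhere outside $C$.

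First regard $Y$ as a $G_1$-space. Proposition \ref{levi}, with $G_1$ in place of $G$ and $V$ in place of $N$, shows that every $V$-invariant $F\in L^\infty(Y)$ satisfies
\begin{equation}\label{ainv}
F(xa_t)=F(x)\qquad\text{for each }t\text{ and almost every }x\in C.
\end{equation}
By the remark, the functions in $\mathcal A$ are $A$-invariant.

Next put $V_0=V$, and let $V_{j+1}$ be the normalizer of $V_j$ in $N$. Since $N$ is nilpotent, $V_j=N$ for large $j$. Assume that the functions in $\mathcal A$ are $V_j$-invariant, and take $f\in\mathcal A$ and $n\in V_{j+1}$. The function $F(x)=f(xn)$ is $V_j$-invariant, and so satisfies \eqref{ainv}. Using also the $A$-invariance of $f$, we get
$$f(xa_{-t}na_t)=f(xa_{-t}n)=f(xn)\qquad\text{for almost every }x\in C.$$
As $t\to\infty$ the element $a_{-t}na_t$ tends to $1$, so the left side tends to $f(x)$ in measure. Hence $f(xn)=f(x)$ almost everywhere on $C$. By the remark and induction, the functions in $\mathcal A$ are $N$-invariant.

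Finally apply Proposition \ref{levi} to $G$ itself. With the remark, it shows that these functions are $L$-invariant, and $Q=LN$.
\hfill$\Box$
\medskip

Neither the form of $V$ nor the quasi-invariance of the measure under all of $G$ can simply be dropped. The group of all upper triangular unipotent matrices in $SL_3(\RR)$ acts on row vectors with noncompact stabilizers, and hence recurrently. It preserves the first coordinate, which the diagonal group does not. As for the measure, Dal'Bo, Farre, Landesberg and Minsky \cite{DFLM} construct conservative horocycle-invariant measures that are singular to all their other translates under the geodesic flow.

\subsection{The proof of Theorem \ref{main}}
Theorem \ref{main} is the case of the next result in which $G$ has rank one and $V=U$. The translation into the language of endpoints and harmonic functions was given in Section \ref{manifolds}.

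\begin{thm}\label{quotient}
Let $G$ have any rank, let $\Gamma$ be a discrete subgroup, and let $D\subset\Gamma\bs G$ be the set of escaping points. Then $D$ is $Q$-invariant up to a null set, and every $V$-invariant function in $L^\infty(\Gamma\bs G)$ agrees outside $D$ with a $Q$-invariant function. The action of $V$ is ergodic if and only if $\Gamma$ is ergodic on $G/Q$ and the complement of $D$ has positive measure.
\end{thm}

\begin{proof}
Let $C$ be the complement of $D$. By Proposition \ref{recurrent}, Theorem \ref{mautner} applies to $C$. It shows that $f\one_C$ is $Q$-invariant for every bounded $V$-invariant $f$, which proves the first two assertions.

Suppose that $\Gamma$ is ergodic on $G/Q$ and $\mu(C)>0$. Then $Q$ is ergodic on $\Gamma\bs G$. So $C$ has full measure and every $V$-invariant function is constant.

Conversely, suppose that $V$ is ergodic. Then so is the larger group $Q$. Since $\mu$ has full support, almost every $V$-orbit is dense. An orbit in $D$ is closed and null, so it is not dense. Therefore $\mu(D)=0$.
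\end{proof}

\subsection{Critical rays and the Dirichlet polyhedron}
Let $S=\Gamma\bs X$ be a hyperbolic manifold. As in \cite{HS}, a ray in $S$ is \emph{critical} if it realizes the distance between any two of its points. Let $\Delta\subset\partial X$ be the set of endpoints of the rays from $o$ that project to critical rays. It is the boundary at infinity of the Dirichlet polyhedron centered at $o$. If $b_\xi$ is the Busemann function that vanishes at $o$ and decreases toward $\xi$, then
$$\xi\in\gamma\Delta\iff b_\xi\text{ attains its minimum over }\Gamma o\text{ at }\gamma o .$$
For the full horospherical group, escaping frames correspond to critical rays. In constant curvature the following is essentially contained in the work of Sullivan and Kaimanovich cited above.

\begin{cor}\label{dirichlet}
Let $V=N$. Up to a null set, the frame $\Gamma g$ is escaping if and only if $g^+\in\Gamma\Delta$. The group $N$ is ergodic on $\Gamma\bs G$ if and only if $S$ is Liouville.
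\end{cor}

\begin{proof}
The points $gna_to$, with $n\in N$ and $t\geq0$, fill a horoball centered at $g^+$. If $\Gamma g$ is escaping, each bounded neighborhood of this horoball contains only finitely many points of $\Gamma o$. So $b_{g^+}$ attains its minimum over $\Gamma o$, and $g^+\in\Gamma\Delta$.

For $\gamma\neq1$, the set $\Delta\cap\gamma\Delta$ lies in the zero set of $\xi\mapsto b_\xi(\gamma o)$. This function is real analytic and not identically zero, so $\Delta\cap\gamma\Delta$ is null. Thus almost every frame $x$ with endpoint in $\Gamma\Delta$ has a unique lift $g$ with $g^+\in\Delta$. Write $g\in Ka_sN$ and put $f(x)=\arctan s$. Put $f=0$ at all other frames. Then $f$ is $N$-invariant, and $f(xa_1)>f(x)$ for almost every $x$ with endpoint in $\Gamma\Delta$. By Propositions \ref{recurrent} and \ref{levi}, almost all such frames are escaping.

If $\Delta$ has positive measure, split it into two parts of positive measure. Their $\Gamma$-orbits show that $\Gamma$ is not ergodic on $\partial X$. So when $S$ is Liouville, almost no frame escapes. The last assertion now follows from Theorem \ref{quotient}.
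\end{proof}

\section{Manifolds on which almost no frame escapes}\label{none}

We do not decide whether the second condition in Theorem \ref{main} follows from the first on every hyperbolic manifold. It does so for two large classes.

\begin{thm}\label{covers}
Let $S$ be a hyperbolic manifold satisfying one of the following:
\begin{enumerate}
\item[(a)] $\liminf_{R\to\infty}e^{-\kappa R}\vol B(p,R)=0$;
\item[(b)] $S$ is a regular cover of a closed manifold.
\end{enumerate}
Then $V$ is ergodic on $\Gamma\bs G$ if and only if $S$ is Liouville.
\end{thm}

The point is that escaping frames force the geodesics from $p$ to spread over a large volume. For a Borel set $Z\subset S$, let $Z^R$ be its open $R$-neighborhood. Let $\sigma_t(Z)$ be the normalized Haar measure of $\{k\in K:\pi(ka_to)\in Z\}$.

\begin{lemma}\label{spread}
If $\mu(D)>0$, there are positive constants $\eta,c_0,R$ such that, for all $t\geq0$ and all Borel sets $Z\subset S$,
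$$\sigma_t(Z)\geq1-\eta\quad\Longrightarrow\quad\vol(Z^R)\geq c_0\,e^{\kappa t}.$$
\end{lemma}

\begin{proof}
Choose a compact set $B$ with $\mu(B\cap D)>0$. The function $T_B$ is finite on $D$. So Lemma \ref{wander} provides a set $W$ of positive measure with $T_W\leq c$, which is the injective image of a bounded set $\widetilde W\subset G$. For every $y$,
\begin{equation}\label{thin}
T_{Wa_t}(y)=\int_V\one_W(ya_{-t}\delta_t(v))\,dv=e^{-\kappa t}\,T_W(ya_{-t})\leq c\,e^{-\kappa t}.
\end{equation}

Write the points of $\widetilde W$ as $g=ka_sn$, where $s$ and $n$ range over bounded sets. There is an $R_1$ such that, for all these points and all $t\geq0$,
$$d(ga_to,ka_to)=d(a_s\delta_{-t}(n)o,o)<R_1 .$$
In these coordinates, Haar measure is the product of Haar measure on $K$ and a Radon measure on $AN$. So there is an $\eta>0$ such that any set of $k$ of measure at least $1-\eta$ accounts for at least half of the measure of $\widetilde W$. Let $E$ be the set of frames based in $Z^{R_1}$. If $\sigma_t(Z)\geq1-\eta$, it follows that $\mu(Wa_t\cap E)\geq\mu(W)/2$.

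Let $J$ be a compact symmetric neighborhood of $1$ in $V$, with Haar measure $|J|$. Choose $R$, independent of $Z$, so that the frames in $EJ$ are based in $Z^R$. By the invariance of $\mu$ and by \eqref{thin},
$$|J|\,\mu(Wa_t\cap E)=\int_Y\int_J\one_{Wa_t\cap E}(yv)\,dv\,d\mu(y)\leq c\,e^{-\kappa t}\vol(Z^R).$$
The lemma follows.
\end{proof}

\noindent\emph{Proof of Theorem \ref{covers}.}
By Theorem \ref{quotient}, we need only show that $\mu(D)=0$ when $S$ is Liouville. Suppose that $\mu(D)>0$, and let $\eta,c_0,R$ be as in Lemma \ref{spread}. The closed ball of radius $t$ about $p$ has $\sigma_t=1$. Hence $\vol B(p,t+R)\geq c_0e^{\kappa t}$ for all $t$, which rules out (a).

Assume (b). Let $\widetilde X_s$ be Brownian motion in $X$ started at $o$, let $X_s=\pi(\widetilde X_s)$, and let $q_s$ be the heat kernel of $S$. We use three known facts.
\begin{itemize}
\item On a Liouville regular cover of a closed manifold, $s^{-1}\log q_s(p,X_s)\to0$ in probability. This is Kaimanovich's entropy criterion \cite{kai86}.
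\item Since the curvature of $X$ is at most $-1$, there is an $\ell>0$ such that $r_s=d(o,\widetilde X_s)$ exceeds $\ell s$ with probability tending to $1$.
\item There is a $c_1>0$ such that $q_{s+1}(p,y')\geq c_1q_s(p,y)$ whenever $s\geq1$ and $d(y,y')\leq R$. This is the Harnack inequality of Li and Yau \cite{LY}.
\end{itemize}
Put $\epsilon=\kappa\ell/2$ and $Z_s=\{y\in S:q_s(p,y)\geq e^{-\epsilon s}\}$. For large $s$, the event that $X_s\in Z_s$ and $r_s\geq\ell s$ has probability at least $1-\eta$. The law of $\widetilde X_s$ is $K$-invariant, so the conditional probability of $X_s\in Z_s$ given $r_s=t$ is $\sigma_t(Z_s)$. Hence $\sigma_t(Z_s)\geq1-\eta$ for some $t\geq\ell s$, and Lemma \ref{spread} gives
$$\vol(Z_s^R)\geq c_0\,e^{2\epsilon s}.$$
On the other hand, $q_{s+1}(p,\cdot)$ has integral $1$ and is at least $c_1e^{-\epsilon s}$ on $Z_s^R$. So $\vol(Z_s^R)\leq c_1^{-1}e^{\epsilon s}$. For large $s$ the two bounds are incompatible.
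\hfill$\Box$
\medskip

Nilpotent covers of closed manifolds are Liouville \cite{LS}, so all their unipotent flows are ergodic. This includes $\ZZ^3$-covers, on which the geodesic flow is not ergodic.

\section{Moore's theorem holds when the geodesic flow is ergodic}\label{last}

\begin{thm}\label{moorethm}
Let $S=\Gamma\bs X$ be a hyperbolic manifold. The geodesic flow of $S$ is ergodic if and only if every element of $G$ without a fixed point in $X$ acts ergodically on $\Gamma\bs G$.
\end{thm}

\begin{proof}
If $a_1$ is ergodic on $Y=\Gamma\bs G$, then the geodesic flow is ergodic. For the converse, assume that the geodesic flow is ergodic. Then $Q\supset MA$ is ergodic on $Y$. An ergodic flow whose measure is not carried by one orbit is conservative, so almost every ray $xa_t$ visits some compact set at arbitrarily large times. Such a frame $x$ is not escaping, whatever the choice of $V$. By Theorem \ref{quotient}, the group $N$ and all one-parameter unipotent subgroups are ergodic.

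Let $g\in G$ have no fixed point in $X$. By the Jordan decomposition, after conjugating $g$ and inverting it if necessary, there are two cases. Either $g=ma_\tau$ with $m\in M$ and $\tau>0$, or $g=mu_1$, where $U=\{u_s\}$ is unipotent and $m$ commutes with $U$ and lies in a compact subgroup.

In both cases $g$ is conservative. Indeed, the powers of $m$ are bounded and the flows $a_t$ and $u_s$ are recurrent, so almost every $g$-orbit visits some compact set infinitely often. But a wandering set $W$ satisfies $\sum_k\mu(Wg^k\cap E)\leq\mu(E)<\infty$ for every compact $E$, and so must be null.

Let $f:Y\to[0,1]$ be a Borel function that is $g$-invariant at every point. We must show that $f$ is constant almost everywhere.

Case I: $g=ma_\tau$. This is Hopf's argument, in the conservative form found in \cite{coudene}. Apply Lemma \ref{density} with $Z=N$, with $\varphi=f$, with the contractions $\delta_{-k\tau}$, and with $\theta$ invariant under conjugation by $M$. Since $xng^k=xg^k\,\delta_{-k\tau}(m^{-k}nm^k)$, we have
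$$\int_N|f(xn)-f(x)|\,d\theta(n)=\omega_k(xg^k)$$
for every $k\geq1$. Let $B$ be a set on which $\omega_k\to0$ uniformly. Almost every $x\in B$ has $xg^k\in B$ for infinitely many $k\geq1$, so the left side vanishes at $x$. Every set of positive measure contains such a $B$ of positive measure. Hence $f$ is $N$-invariant, and so constant.

Case II: $g=mu_1$. It suffices to show that $f$ is $U$-invariant. Convolution along $U$ preserves $g$-invariance. So we may assume that $\varphi_x(s)=f(xu_s)$ is continuous in $s$ for every $x$. Note that $\varphi_{xg}=\varphi_x$.

Write $u_s=\exp(s\mathsf e)$. By the Jacobson--Morozov theorem there is an $\mathsf h$ with $[\mathsf h,\mathsf e]=\mathsf e$. Averaging over the compact closure of the group generated by $m$, we may assume that $\Ad(m)\mathsf h=\mathsf h$. Then $b_r=\exp(r\mathsf h)$ commutes with $m$, and $u_sb_r=b_ru_{se^{-r}}$. Therefore $g^kb_{r/k}=b_{r/k}\,u_{k(e^{-r/k}-1)}\,g^k$, and
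\begin{equation}\label{shear}
\varphi_{xg^kb_{r/k}}(0)=\varphi_{xb_{r/k}}\big(k(e^{-r/k}-1)\big).
\end{equation}
Apply Lemma \ref{density} to the flow $b_r$ and the map $x\mapsto\varphi_x\in C(\RR)$, with $\epsilon_k=1/k$. Let $B$ be a set on which $\omega_k\to0$ uniformly, and let $x\in B$ satisfy $xg^k\in B$ for infinitely many $k\geq1$. Along these $k$, and in measure with respect to $r$, the left side of \eqref{shear} tends to $\varphi_x(0)$ and the right side tends to $\varphi_x(-r)$. So $\varphi_x$ is constant. As in Case I, this holds for almost every $x\in Y$, and $f$ is $U$-invariant.
\end{proof}

By the tameness theorem \cite{agol,CG} and a theorem of Canary \cite{canary}, the geodesic flow of a hyperbolic $3$-manifold with finitely generated fundamental group is ergodic exactly when its limit set is the whole sphere. Hence we have

\begin{cor}
Let $\Gamma\subset PSL_2(\mathbb C)$ be finitely generated, discrete and torsion-free, with limit set the whole sphere. Then every parabolic or loxodromic element of $PSL_2(\mathbb C)$ acts ergodically on $\Gamma\bs PSL_2(\mathbb C)$.
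\end{cor}

\end{document}
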